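\documentclass[12pt]{amsart}
\usepackage{geometry}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\Spec}{\mathrm{Spec}\,}
\newcommand{\rhob}{\bar{\rho}}
\newcommand{\Qpb}{\overline{\mathbb{Q}}_p}
\newcommand{\Zpb}{\overline{\mathbb{Z}}_p}
\newcommand{\cten}{\hat{\otimes}}

\title{Local components of $p$-adic automorphic Galois representations and a Grunwald--Wang theorem for big Hecke algebras.}
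\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Suppose that $p\nmid 2n$. We prove that every continuous $n$-dimensional $p$-adic representation of the Galois group of a $p$-adic field is a local component of the Galois representation attached to a point of the big Hecke algebra of a definite unitary group. This follows from a structure theorem over a fixed CM field, which describes a new quotient of the Hecke algebra in terms of the local deformation rings at a set $\Sigma$ of $p$-adic places. Under hypotheses on the residual representation, the components at $\Sigma$ can be prescribed arbitrarily, with fixed determinant, if and only if $\Sigma$ carries at most the fraction $(n+2)/(2n+2)$ of the degree. As an application to classical forms, we show that the forms of one level already give a Zariski dense subset of every potentially diagonalizable component of the crystalline deformation spaces of regular weight.
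\end{abstract}

\maketitle
\pagestyle{plain}
\footnote{2020 Mathematics Subject Classification 11F80 (primary), 11F33, 11F85 (secondary).

Keywords: Galois deformation rings, big Hecke algebras, infinite fern, Grunwald--Wang theorem.}
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction.}
\subsection{Background.}
Let $K$ be a finite extension of $\Q_p$, with absolute Galois group $G_K$. Many local theorems are proved by realizing a local object as a component of a global one. For characters this is done by the theorem of Grunwald and Wang. For the local Langlands correspondence one uses that supercuspidal representations are, up to twist, components of automorphic representations. In the $p$-adic Langlands program the local objects are all the continuous representations $r:G_K\rightarrow \GL_n(\Qpb)$. They move in families of large dimension, whereas algebraic automorphic representations are countable. One is therefore led to the following question.

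\smallskip
\emph{Is every $r$ a local component of the Galois representation attached to a $p$-adic system of Hecke eigenvalues, that is, to a point of a big Hecke algebra?}
\smallskip

Caraiani, Emerton, Gee, Geraghty, Pa\v{s}k\=unas and Shin discuss this hope in \S1.3 of \cite{CEGGPS16}. They point out an obstacle, namely that the locally algebraic vectors of completed cohomology are classical, and they use patching instead. The known globalization theorems prescribe less than $r$ itself.
\begin{itemize}
\item The reduction of $r$ can be globalized when $p\nmid 2n$, by work of Calegari \cite{Ca12} and Emerton--Gee \cite{EG14}, \cite{EG23}.
\item For $r$ potentially semi-stable, one can often prescribe the irreducible component of a local deformation ring on which $r$ lies. See \cite{BGGT14}, \cite{CEG22} and, for arbitrary regular weights in dimension two, the recent article of Emerton--Gee--Pan--Zhu \cite{EGPZ26}.
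\item Purely Galois theoretic methods give finitely ramified lifts whose local components are prescribed modulo a power of $p$ \cite{FKP21}, and lifts with prescribed Frobenius polynomials if infinitely many primes may ramify \cite{KLR05}.
\end{itemize}

In this article we answer the question positively whenever $p\nmid 2n$, which is the generality of \cite{CEGGPS16} (Theorem \ref{introA}). The obstacle above does not arise, because the representations which we construct need not be de Rham at the other $p$-adic places. We also determine, for a fixed CM field and under hypotheses on the residual representation, how many $p$-adic components can be prescribed at once (Theorem \ref{introsharp}), and we give an application to classical automorphic forms (Theorem \ref{introC}).

\subsection{Overview.}
We describe the sections in turn. Throughout, $n\geqq 2$ and $p\nmid 2n$.

\smallskip

In \S2 we study deformations of a polarized mod $p$ representation $\rhob$ attached to an imaginary CM field $F$. Let $N$ be the degree of the maximal totally real subfield $F^+$, let $\Sigma$ be a set of $p$-adic places of $F^+$, and let $d_\Sigma$ be the sum of their local degrees. We show that, after allowing ramification at finitely many auxiliary places, the global deformation ring with fixed determinant becomes formally smooth over the \emph{unrestricted} local rings at $\Sigma$. The auxiliary places are found by Ramakrishna's argument \cite{Ra02}, in the form given to it in \cite{Ta03} and \cite{CHT08}, and the use of framings to work over local rings is due to Kisin \cite{Ki09}. We apply the argument with the zero Selmer condition at $\Sigma$, and we make up for the loss by imposing no condition at the other $p$-adic places.

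\smallskip

In \S3 we identify the ring so obtained with a quotient $\T_Q$ of a big Hecke algebra. Here we use the infinite fern of Gouv\^ea--Mazur \cite{GM98} and Chenevier \cite{Ch11}, in the form proved by Hellmann--Margerin--Schraen \cite{HMS22}: the tangent spaces of the finite slope families through a classical point span the whole tangent space, so that classical points fill out irreducible components. Formal smoothness and a theorem of B\"ockle--Iyengar--Pa\v{s}k\=unas \cite{BIP23} show that our ring has only one component up to twist. In the next statement $M$ is the trace zero adjoint representation of $\rhob$, $R^\psi_\Sigma$ is the completed tensor product of the local lifting rings with determinant $\psi$, and $\Gamma_S$ is the anticyclotomic pro-$p$ Galois group unramified outside $S$. A lift is called pro-automorphic if it comes from a point of a big Hecke algebra.

\begin{thm}[Theorem \ref{main}]
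Assume that $F/F^+$ is unramified at all finite places, that $\rhob$ is large (Definition \ref{large}) and potentially diagonalizably automorphic, and that $\rhob$ is unramified outside a finite set $S$ of split places containing the $p$-adic ones. Assume that $\rH^2(G_u,M)=0$ for $u\in S\setminus\Sigma$ and that
$$(n^2-1)d_\Sigma+\sum_{v\in\Sigma}\dim \rH^0(G_v,M)\leqq \frac{(n-1)(n+2)}{2}N.$$
Then there is a finite set $Q$ of auxiliary places such that
$$\T_Q[[X_1,\dots,X_{(n^2-1)\#\Sigma}]]\cong R^\psi_\Sigma[[Y_1,\dots,Y_g]]\cten\cO[[\Gamma_S]]$$
for some $g\geqq 0$. Any lifts of the $\rhob|_{G_v}$ $(v\in\Sigma)$ with determinant $\psi$ are the local components of one pro-automorphic lift of $\rhob$.
\end{thm}

We then prove that the bound on $d_\Sigma$ cannot be improved.

\begin{thm}[Corollary \ref{sharp}]\label{introsharp}
Keep the above hypotheses except the inequality, and assume that $\mathrm{End}_{G_v}(\rhob)$ consists of scalars for $v\in\Sigma$. Then every family of lifts at $\Sigma$ with determinant $\psi$ comes from a pro-automorphic lift with determinant $\psi$, of some tame level, if and only if
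$$\frac{d_\Sigma}{N}\leqq\frac{n+2}{2n+2}.$$
\end{thm}

For example, the inequality holds for every $n$ when $F^+$ is real quadratic and $\Sigma$ is one of two places above $p$.

\smallskip

In \S4 we start from an arbitrary $\bar r:G_K\rightarrow\GL_n(\overline{\F}_p)$ and construct a global situation to which these results apply. We obtain our main theorem.

\begin{thm}[Theorem \ref{global}]\label{introA}
Let $r:G_K\rightarrow\GL_n(\Qpb)$ be any continuous representation. There are an imaginary CM field $F$, a place $\tilde v$ with $F_{\tilde v}\cong K$, and a pro-automorphic polarized representation $\rho$, irreducible on $G_F$, such that $\rho|_{G_{F_{\tilde v}}}\cong r$. The field and the tame level depend only on the reduction $\bar r$ of $r$, and the framed Hecke algebra is faithfully flat over the universal lifting ring of $\bar r$.
\end{thm}

The patching method shows that classical points are dense in suitable components of the crystalline deformation spaces, but it uses infinitely many tame levels (see \S1.3 of \cite{CEGGPS16}). Our last theorem says that one level is enough, for all weights at once.

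\begin{thm}[Theorem \ref{classical}]\label{introC}
For every $\bar r$ there are $F$, $\tilde v$ and a finite set $Q$ of places prime to $p$ with the following property. Let $C$ be any potentially diagonalizable component of a space of crystalline lifts of $\bar r$ with regular weights. Then the unramified twists of the representations $r_\iota(\pi)|_{G_{F_{\tilde v}}}$, for $\pi$ regular algebraic, conjugate self-dual, cuspidal and unramified outside $Q$, meet $C$ in a Zariski dense subset.
\end{thm}

The limits of these results are discussed in Remark \ref{limits}.

\subsection*{Notation.}
Let $E\subseteq\Qpb$ be a finite extension of $\Q_p$ with ring of integers $\cO$ and residue field $\F$. We enlarge $E$ when convenient. Let $\mathcal{C}_\cO$ be the category of Artin local $\cO$-algebras with residue field $\F$. Completed tensor products are taken over $\cO$. All representations are continuous. We write $\varepsilon$ for the $p$-adic cyclotomic character and $\bar\varepsilon$ for its reduction. Frobenius elements are arithmetic, and $h^i$ is the dimension of $\rH^i$.

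Let $F$ be an imaginary CM field, $F^+$ its maximal totally real subfield, $N:=[F^+:\Q]$, $\delta$ the quadratic character of $F/F^+$, and $c$ a complex conjugation. Let $S_p$ be the set of places of $F^+$ above $p$. For a finite set $S\supseteq S_p$ of finite places, $G_S$ is the Galois group of the maximal extension of $F^+$ unramified outside $S$ and infinity. If $u$ splits in $F$, we choose a place $\tilde u$ of $F$ above $u$ and a decomposition group $G_u\subseteq G_F$ at $\tilde u$. We put $d_u:=[F^+_u:\Q_p]$ for $u\in S_p$, $d_u:=0$ otherwise, and $d_\Sigma:=\sum_{v\in\Sigma}d_v$.

We fix $\iota:\Qpb\cong\mathbb{C}$, and write $r_\iota(\pi)$ for the representation of $G_F$ attached to a regular algebraic, conjugate self-dual, cuspidal automorphic representation $\pi$ of $\GL_n(\mathbb{A}_F)$. A de Rham representation is regular if its Hodge--Tate weights are distinct for each embedding. For the notion of potential diagonalizability, see \S1.4 of \cite{BGGT14}.

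\section{Global deformation rings over local deformation rings.}
This section is purely Galois theoretic.

\subsection{Review of polarized deformations.}
Following \S2.1 of \cite{CHT08}, let $\cG_n:=(\GL_n\times\GL_1)\rtimes\{1,j\}$ with $j(g,a)j^{-1}=(a\,{}^tg^{-1},a)$, and define $\nu:\cG_n\rightarrow\GL_1$ by $\nu(g,a)=a$, $\nu(j)=-1$. The group $\cG_n$ acts on $\mathfrak{gl}_n$, with $j$ acting by $X\mapsto-{}^tX$. A homomorphism $\rho:G_{F^+}\rightarrow\cG_n(A)$ is \emph{polarized} if the inverse image of the identity component is $G_F$ and $\nu\circ\rho=\varepsilon^{1-n}\delta^n$. We regard its restrictions to subgroups of $G_F$ as $\GL_n$-valued.

Fix a polarized $\rhob:G_{F^+}\rightarrow\cG_n(\F)$, where $\F$ contains the eigenvalues of all elements of $\rhob(G_F)$. Put $M:=\mathfrak{sl}_n(\F)$. Since $p\nmid n$, we have $\mathfrak{gl}_n(\F)=M\oplus\F(\delta)$, and the trace form identifies $M$ with its dual. A complex conjugation acts on $M$ by $X\mapsto -A\,{}^tXA^{-1}$ with $A$ symmetric, so its invariants have dimension $n(n-1)/2$.

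\begin{defn}\label{large}
We say that $\rhob$ is \emph{large} if the following hold.
\begin{itemize}
\item[(1)] The group $H:=\rhob(G_{F(\zeta_p)})$ is adequate in the sense of \cite{Th12}. In particular $\rH^1(H,M)=0$.
\item[(2)] $M$ is an absolutely irreducible representation of $G_F$.
\item[(3)] There is $\sigma\in G_F$ with $\bar\varepsilon(\sigma)\neq1$ such that $\rhob(\sigma)$ has two simple eigenvalues of the form $\bar\varepsilon(\sigma)\lambda$ and $\lambda$.
\end{itemize}
\end{defn}

Condition (3) implies $\zeta_p\notin F$. If $\zeta_p\notin F$ and $\rhob(G_F)=\rhob(G_{F(\zeta_p)})=\GL_n(\F_{p^m})$ with $m$ sufficiently large, then $\rhob$ is large: (1) is Lemma A.1 of \cite{EG14}, and (2), (3) are clear. \emph{In \S2 and \S3 we always assume that $\rhob$ is large.}

Let $S\supseteq S_p$ be a finite set such that $\rhob$ factors through $G_S$. The polarized lifts of $\rhob$ to $G_S\rightarrow\cG_n(A)$, up to conjugation by $1+\mathrm{M}_n(\m_A)$, are pro-represented by a complete noetherian local $\cO$-algebra $R_S$ (\S2.2 of \cite{CHT08}). By a \emph{determinant} we mean a character $\psi:G_F\rightarrow\cO^\times$, unramified outside $S$, which lifts $\det\rhob|_{G_F}$ and satisfies $\psi\psi^c=\varepsilon^{n(1-n)}$. Let $R^\psi_S$ be the quotient of $R_S$ on which $\det\rho|_{G_F}=\psi$.

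Let $\Gamma_S$ be the largest abelian pro-$p$ quotient of $G_F$ which is unramified outside $S$ and on which $c$ acts by $-1$. A polarized lift can be twisted by a character $\Gamma_S\rightarrow1+\m_A$, leaving $\rho(c)$ unchanged. As $n$-th roots exist uniquely in $1+\m_A$, every deformation is in a unique way a twist of one with determinant $\psi$. Thus
\begin{equation}\label{twist}
R_S\cong R^\psi_S\cten\cO[[\Gamma_S]].
\end{equation}

\subsection{Local conditions.}
Let $u$ be a finite place which splits in $F$. Let $R^\square_u$ be the universal lifting ring of $\rhob|_{G_u}$ and $R^{\square,\psi}_u$ its quotient with determinant $\psi|_{G_u}$. For $\Sigma\subseteq S_p$ consisting of split places, put $R^\psi_\Sigma:=\cten_{v\in\Sigma}R^{\square,\psi}_v$.

\begin{thm}\label{bip}
The ring $R^\psi_\Sigma$ is a domain, flat over $\cO$ of relative dimension $(n^2-1)(\#\Sigma+d_\Sigma)$.
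\end{thm}
\begin{proof}
For one place, and for every choice of $\cO$, this is proved in \S5 of \cite{BIP23}. The case of several places follows by Lemma 3.3 of \cite{BGHT11}.
\end{proof}

\begin{defn}
A \emph{local condition} at $u$ is a functor $\cD_u$ of lifts of $\rhob|_{G_u}$ which is represented by a quotient of $R^\square_u$, and is stable under conjugation by $1+\mathrm{M}_n(\m_A)$ and under twisting by characters $G_u\rightarrow1+\m_A$. It is \emph{liftable} if, for every surjection $A\rightarrow A'$ in $\mathcal{C}_\cO$, every $r\in\cD_u(A')$ and every lift $\eta$ of $\det r$ to $A$, some element of $\cD_u(A)$ with determinant $\eta$ lifts $r$.
\end{defn}

Let $L_u\subseteq\rH^1(G_u,M)$ be the subspace given by the first order lifts in $\cD_u$ with constant determinant, and put
$$e(\cD_u):=\dim L_u-h^0(G_u,M).$$
If $I\subseteq A$ is an ideal with $\m_AI=0$, if $r\in\cD_u(A)$, and if a cocycle $z$ has class in $L_u\otimes I$, then $(1+z)r\in\cD_u(A)$, because $\cD_u$ is pro-representable and stable under conjugation. We need three local conditions.

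\begin{lemma}\label{unres}
If $\rH^2(G_u,M)=0$, the functor of all lifts is liftable, and $e(\cD_u)=(n^2-1)d_u$.
\end{lemma}
\begin{proof}
The obstructions to lifting with a given determinant lie in $\rH^2(G_u,M)$. The value of $e$ is the local Euler characteristic formula.
\end{proof}

\begin{lemma}\label{ord}
Assume that $F^+_u=\Q_p$ and that $\rhob|_{G_u}=\bar\chi_1\oplus\cdots\oplus\bar\chi_n$ for distinct unramified characters $\bar\chi_i$. The lifts which preserve a flag lifting the standard flag form a liftable local condition, with $e(\cD_u)=(n-1)(n+2)/2$.
\end{lemma}
\begin{proof}
Since the $\bar\chi_i$ are distinct, the flag is unique and the condition is closed (compare \S2.4.2 of \cite{CHT08}). Let $\mathfrak{b}\subseteq M$ be the upper triangular matrices. This is a direct summand of $M$ as a $G_u$-module, and it contains $M^{G_u}$. As $\bar\varepsilon$ is ramified, local duality gives $\rH^2(G_u,M)=0$, so $\rH^2(G_u,\mathfrak{b})=0$. Hence the condition is liftable, $L_u=\rH^1(G_u,\mathfrak{b})$, and $e(\cD_u)=\dim\mathfrak{b}$.
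\end{proof}

We call this the \emph{ordinary condition}. The third condition is Ramakrishna's (see \S2.4.7 of \cite{CHT08}). A \emph{Ramakrishna place} is a split place $u\nmid p$, of norm $q\not\equiv1\pmod p$, at which $\rhob$ is unramified, together with two simple eigenvalues $q\lambda$, $\lambda$ of $\rhob(\sigma)$ for a Frobenius element $\sigma\in G_u$. Choose a basis in which $\rhob(\sigma)=\mathrm{diag}(q\lambda,\lambda,\bar\Phi)$ with $\bar\Phi\in\GL_{n-2}(\F)$, and define linear forms on $M$ by
$$\alpha(X):=X_{11}-X_{22},\qquad\beta(X):=X_{21}.$$
Both are non-zero. The form $\alpha$ is $\sigma$-invariant on $M$, and $\beta$ is $\sigma$-invariant on $M(1)$. Let $\tau$ generate the maximal pro-$p$ quotient of the inertia group. A lift $r$ is the same as a pair $(r(\sigma),r(\tau))$ lifting $(\rhob(\sigma),1)$ with $r(\sigma)r(\tau)r(\sigma)^{-1}=r(\tau)^q$. The \emph{Ramakrishna condition} consists of the lifts which are conjugate under $1+\mathrm{M}_n(\m_A)$ to one of the form
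\begin{equation}\label{ramform}
r(\sigma)=\mathrm{diag}(qa,a,\Phi),\qquad r(\tau)=1+yE_{12}.
\end{equation}

\begin{lemma}\label{ram}
Let $u$ be a Ramakrishna place and $\cD_u$ the Ramakrishna condition.
\begin{itemize}
\item[(1)] $\cD_u$ is a liftable local condition and $e(\cD_u)=0$.
\item[(2)] An unramified class $\xi\in\rH^1(G_u,M)$ lies in $L_u$ if and only if $\alpha(\xi(\sigma))=0$. An unramified class $\phi\in\rH^1(G_u,M(1))$ lies in the annihilator $L_u^\perp$ if and only if $\beta(\phi(\sigma))=0$.
\item[(3)] $\cD_u$ defines an irreducible component of $\Spec(R^\square_u\otimes_\cO\Qpb)$.
\end{itemize}
\end{lemma}
\begin{proof}
By Hensel's lemma, $r(\sigma)$ determines a decomposition $A^n=V_1\oplus V_2\oplus V'$ lifting the given one. The condition says that the eigenvalues on $V_1$ and $V_2$ have ratio $q$, and that $r(\tau)-1$ kills $V_1\oplus V'$ and maps $V_2$ to $V_1$. So it is closed. It is stable under twisting, since all characters $G_u\rightarrow1+\m_A$ are unramified. The parameters $a,\Phi,y$ in (\ref{ramform}) can be lifted freely, and the determinant can then be corrected by a twist. Hence $\cD_u$ is liftable and is represented by a power series ring.

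From (\ref{ramform}) we read off
$$L_u=\{\xi\in\rH^1_{\mathrm{ur}}(G_u,M)\mid\alpha(\xi(\sigma))=0\}\oplus\rH^1(G_u,\F E_{12}).$$
Here $\F E_{12}\cong\F(1)$, and the last summand is a line spanned by a ramified class. As $\dim\rH^1_{\mathrm{ur}}=h^0$, we get $e(\cD_u)=0$. Unramified classes annihilate each other, and $\rH^1(G_u,\F E_{12})$ pairs perfectly with $\rH^1(G_u,\F E_{21}(1))$. This gives (2).

The power series ring above has relative dimension $(\dim L_u+1)+n^2-h^0(G_u,\mathfrak{gl}_n)=n^2$. Since $R^\square_u[1/p]$ is equidimensional of dimension $n^2$ (\S1.3 of \cite{BGGT14}), (3) follows.
\end{proof}

\subsection{Formal smoothness over the local rings.}
A \emph{datum} $\cS=(S,\Sigma,\{\cD_u\}_{u\in S\setminus\Sigma})$ consists of a set $S$ as above, all of whose places split in $F$, a subset $\Sigma\subseteq S_p$, and liftable local conditions $\cD_u$. Let $R_\cS$ and $R^\psi_\cS$ be the quotients of $R_S$ and $R^\psi_S$ defined by the $\cD_u$. No condition is imposed at $\Sigma$. The decomposition (\ref{twist}) holds for these quotients too.

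For $v\in\Sigma$ we put $L_v:=0$. Let $\rH^1_\cS\subseteq\rH^1(G_S,M)$ be the classes which lie in $L_u$ for all $u\in S$, and let $\rH^1_{\cS^\perp}\subseteq\rH^1(G_S,M(1))$ be the classes which lie in $L^\perp_u$ for all $u\in S$. Since $M$ and $M(1)$ have no global invariants, the Greenberg--Wiles formula (Theorem 8.7.9 of \cite{NSW08}) reads
\begin{equation}\label{gw}
\dim\rH^1_\cS-\dim\rH^1_{\cS^\perp}=e(\cS):=\sum_{u\in S\setminus\Sigma}e(\cD_u)-\sum_{v\in\Sigma}h^0(G_v,M)-\frac{n(n-1)}{2}N.
\end{equation}

Consider tuples $(\rho,(g_v)_{v\in\Sigma})$, where $\rho$ is a lift of type $\cS$ with determinant $\psi$ and $g_v\in\mathrm{Ker}(\PGL_n(A)\rightarrow\PGL_n(\F))$, up to the equivalence $(\rho,(g_v))\sim(b\rho b^{-1},(bg_v))$ for $b\in1+\mathrm{M}_n(\m_A)$. The stabilizer of $\rho$ is trivial, so these tuples are pro-represented by a power series ring $R^\psi_\cS[[X]]$ in a set $X$ of $(n^2-1)\#\Sigma$ variables. The lifts $g_v^{-1}\rho|_{G_v}g_v$ define a map $R^\psi_\Sigma\rightarrow R^\psi_\cS[[X]]$.

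\begin{prop}\label{smooth}
If $\rH^1_{\cS^\perp}=0$, then for every determinant $\psi$ there is an isomorphism of $R^\psi_\Sigma$-algebras
$$R^\psi_\cS[[X]]\cong R^\psi_\Sigma[[Y_1,\dots,Y_g]],\qquad g=\sum_{u\in S\setminus\Sigma}e(\cD_u)-\frac{n(n-1)}{2}N.$$
\end{prop}
\begin{proof}
We check formal smoothness. Let $A\in\mathcal{C}_\cO$ and let $I$ be an ideal with $\m_AI=0$. Suppose given a tuple $(\rho,(g_v))$ over $A/I$ and, for $v\in\Sigma$, a lift $r_v$ of $g_v^{-1}\rho|_{G_v}g_v$ to $A$ with determinant $\psi$. Lift $g_v$ to $\tilde g_v$ and put $\rho_v:=\tilde g_vr_v\tilde g_v^{-1}$. For $u\in S\setminus\Sigma$, choose $\rho_u\in\cD_u(A)$ with determinant $\psi$ lifting $\rho|_{G_u}$.

The obstruction to a polarized lift of $\rho$ to $A$ lies in $\rH^2(G_S,\mathfrak{gl}_n(\F))\otimes I$. Its trace vanishes on the subgroup of index two which fixes $F$, because $\psi$ lifts $\det\rho|_{G_F}$. As $p$ is odd, the obstruction lies in $\rH^2(G_S,M)\otimes I$. It is trivial at every $u\in S$ by the existence of the $\rho_u$. By Poitou--Tate duality, the group of such classes is dual to a subgroup of $\rH^1_{\cS^\perp}=0$. So a polarized lift $\tilde\rho$ exists, and after a twist it has determinant $\psi$.

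For $u\in S$ write $\rho_u=(1+z_u)\tilde\rho|_{G_u}$, with $z_u$ a cocycle with values in $M\otimes I$. The Poitou--Tate sequence and the vanishing of $\rH^1_{\cS^\perp}$ show that
$$\rH^1(G_S,M)\rightarrow\bigoplus_{u\in S}\rH^1(G_u,M)/L_u$$
is surjective. Take a global cocycle $z$ such that $z|_{G_u}-z_u$ has class in $L_u\otimes I$ for all $u\in S$, and replace $\tilde\rho$ by $(1+z)\tilde\rho$. Then $\tilde\rho|_{G_u}\in\cD_u(A)$ for $u\notin\Sigma$. For $v\in\Sigma$, the lift $\tilde\rho|_{G_v}$ differs from $\rho_v$ by a coboundary. After multiplying $\tilde g_v$ by an element of $1+M\otimes I$, we have $\tilde g_v^{-1}\tilde\rho|_{G_v}\tilde g_v=r_v$. This proves formal smoothness.

The relative tangent space is an extension of $\rH^1_\cS$ by $\bigoplus_{v\in\Sigma}\rH^0(G_v,M)$, so (\ref{gw}) gives the value of $g$.
\end{proof}

\subsection{Auxiliary places.}
For a finite set $Q$ of Ramakrishna places outside $S$, let $\cS_Q$ be the datum obtained from $\cS$ by adding $Q$ to $S$, with the Ramakrishna conditions. Then $e(\cS_Q)=e(\cS)$ by Lemma \ref{ram}. Also $\Gamma_{S\cup Q}=\Gamma_S$, because the norms of the places in $Q$ are not $1$ modulo $p$.

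\begin{prop}\label{aux}
If $e(\cS)\geqq0$, there is a finite set $Q$ of Ramakrishna places such that $\rH^1_{\cS_Q^\perp}=0$.
\end{prop}

The proof needs one lemma.

\begin{lemma}\label{cheb}
Let $\xi\in\rH^1(G_S,M)$ and $\phi\in\rH^1(G_S,M(1))$ be non-zero. There is a Ramakrishna place $u\notin S$ such that $\xi|_{G_u}\notin L_u$ and $\phi|_{G_u}\notin L_u^\perp$.
\end{lemma}
\begin{proof}
Let $F'$ be the extension of $F^+$ cut out by $\rhob$ and $\bar\varepsilon$. The subgroup $H=\mathrm{Gal}(F'/F(\zeta_p))$ of $\mathrm{Gal}(F'/F^+)$ has index prime to $p$, and $\rH^1(H,M)=0$. Hence $\xi$ and $\phi$ restrict to non-zero equivariant homomorphisms on $G_{F'}$. By (2) of Definition \ref{large}, the image of each of them spans $M$ over $\F$.

Take $\sigma$ as in (3) of Definition \ref{large}, and define $\alpha$ and $\beta$ by means of $\rhob(\sigma)$. Then $\alpha\circ\xi$ and $\beta\circ\phi$ are non-zero homomorphisms $G_{F'}\rightarrow\F$. Fix cocycles representing $\xi$ and $\phi$. For $h\in G_{F'}$ we have $\xi(h\sigma)=\xi(h)+\xi(\sigma)$, and the same for $\phi$. So each of the conditions $\alpha(\xi(h\sigma))=0$ and $\beta(\phi(h\sigma))=0$ defines a subset of $G_{F'}$ of Haar measure at most $1/p\leqq1/3$. Choose $h$ outside both subsets.

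Let $F''\supseteq F'$ be a finite Galois extension of $F^+$ through which both cocycles factor. By the Chebotarev density theorem, there is a place $\tilde u$ of $F$, split over $F^+$, not above $S$ and unramified in $F''$, which has $h\sigma$ as a Frobenius element in $\mathrm{Gal}(F''/F)$. The place $u$ below it has the required properties, by (2) of Lemma \ref{ram}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{aux}]
Suppose that $\rH^1_{\cS^\perp}$ contains a non-zero class $\phi$. By (\ref{gw}), $\rH^1_\cS$ contains a non-zero class $\xi$. Take $u$ as in Lemma \ref{cheb}. Let $\rH$ and $\rH^*$ be the Selmer group and the dual Selmer group defined by the conditions of $\cS$ on $S$ and by $L_u\cap\rH^1_{\mathrm{ur}}(G_u,M)$ at $u$. The latter space has codimension one in $\rH^1_{\mathrm{ur}}(G_u,M)$, and $\xi\notin\rH$. So $\dim\rH=\dim\rH^1_\cS-1$, and the Greenberg--Wiles formula gives $\dim\rH^*=\dim\rH^1_{\cS^\perp}$. Since $\rH^*\supseteq\rH^1_{\cS^\perp}$, the two groups are equal. Therefore
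$$\rH^1_{\cS_{\{u\}}^\perp}\subseteq\rH^*=\rH^1_{\cS^\perp},$$
and the inclusion is strict because $\phi|_{G_u}\notin L_u^\perp$. As $e(\cS_{\{u\}})=e(\cS)$, we conclude by induction.
\end{proof}

\section{Big Hecke algebras and the Grunwald--Wang problem.}
We now show that the rings constructed in \S2 are Hecke algebras, and that the numerical condition cannot be relaxed.

\subsection{Review of automorphic points.}
\begin{defn}
A $\Zpb$-valued point $\rho$ of $R_S$ is \emph{automorphic} if $\rho|_{G_F}\cong r_\iota(\pi)$ for some $\pi$. The \emph{big Hecke algebra} $\T_S$ is the quotient of $R_S$ by the intersection of the kernels of the automorphic points. A lift of $\rhob$ is \emph{pro-automorphic} if it is a $\Zpb$-valued point of $\T_S$ for some finite $S$. We say that $\rhob$ is \emph{potentially diagonalizably automorphic} if it has an automorphic lift which is potentially diagonalizable at all places above $p$.
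\end{defn}

Thus $\T_S$ is the closed $\cO$-subalgebra of $\prod_\pi\Zpb$ generated by the Hecke eigenvalues. When $F/F^+$ is unramified and $S$ consists of split places, base change identifies it with the Hecke algebra acting on the completed cohomology of a definite unitary group, of small enough tame level and localized at $\rhob$. We use only the definition.

The next theorem collects the results on automorphic points which we quote.

\begin{thm}\label{known}
In $(1)$, $(2)$ and $(3)$, assume that all places of $S$ split in $F$ and that $\rhob$ is potentially diagonalizably automorphic.
\begin{itemize}
\item[(1)] For $u\in S$ let $r_u$ be a $\Zpb$-valued lift of $\rhob|_{G_u}$, which is crystalline, regular and potentially diagonalizable if $u\mid p$. Then $R_S$ has an automorphic point $\rho$, with $\pi$ unramified above $p$, such that for each $u\in S$ the lifts $\rho|_{G_u}$ and $r_u$ lie on a common irreducible component of $\Spec(R^\square_u\otimes_\cO\Qpb)$ if $u\nmid p$, and of the locus of crystalline lifts with the weights of $r_u$ if $u\mid p$.
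\item[(2)] A $\Zpb$-valued point of $R_S$ which is regular and potentially diagonalizable at all places above $p$ is automorphic.
\item[(3)] If $F/F^+$ is unramified at all finite places, every automorphic point with $\pi$ unramified above $p$ lies on an irreducible component of $\Spec R_S[1/p]$ in which the automorphic points are Zariski dense.
\item[(4)] If $\rho$ is an automorphic point of $R_S$, then $\rH^1_g(G_S,\mathrm{ad}\,\rho)=0$ and $\rH^2(G_S,\mathrm{ad}\,\rho)=0$. Here $\mathrm{ad}\,\rho=\mathfrak{gl}_n(\Qpb)$, and $\rH^1_g$ consists of the classes which are de Rham at all places above $p$.
\item[(5)] If $\rho$ is automorphic and $u\nmid p$ splits in $F$, then $\rho|_{G_u}$ lies on only one irreducible component of $\Spec(R^\square_u\otimes_\cO\Qpb)$.
\end{itemize}
\end{thm}
\begin{proof}
(1) is Theorem A.4.1 of \cite{BGG13}. (2) is Theorem 4.2.1 of \cite{BGGT14}, in the version for adequate images given in \cite{DG12}. The main theorem of \cite{HMS22} says that the Zariski closure of the automorphic points is a union of irreducible components of the rigid analytic space attached to $R_S$. Its parity hypothesis holds, because $N$ is even when $F/F^+$ is unramified at all finite places. These components correspond to those of $\Spec R_S[1/p]$ by Theorem 2.3.1 of \cite{Co99}, and (3) follows. (4) is the main theorem of \cite{Al16}. (5) follows from local-global compatibility, the genericity of the local components of $\pi$, and Lemma 1.3.2 of \cite{BGGT14}.
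\end{proof}

\subsection{Structure of the new Hecke algebra.}
In this subsection we fix $\Sigma\subseteq S_p$ and assume the following.
\begin{itemize}
\item[(H1)] $F/F^+$ is unramified at all finite places, and all places of $S$ split in $F$.
\item[(H2)] $\rhob$ is large and potentially diagonalizably automorphic.
\item[(H3)] $\rH^2(G_u,M)=0$ for all $u\in S\setminus\Sigma$.
\end{itemize}
Let $\cS$ be the datum in which every $\cD_u$ is the functor of all lifts. For a finite set $Q$ of Ramakrishna places, let $\T_Q$ be the quotient of $R_{\cS_Q}$ by the intersection of the kernels of its automorphic points. This is the quotient of $\T_{S\cup Q}$ cut out by the forms which satisfy the Ramakrishna condition at $Q$. We call it the \emph{$Q$-new Hecke algebra}.

\begin{thm}\label{main}
Assume $(\mathrm{H1})$, $(\mathrm{H2})$ and $(\mathrm{H3})$. If
\begin{equation}\label{ineq}
(n^2-1)d_\Sigma+\sum_{v\in\Sigma}h^0(G_v,M)\leqq\frac{(n-1)(n+2)}{2}N,
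\end{equation}
there is a finite set $Q$ of Ramakrishna places with $\rH^1_{\cS_Q^\perp}=0$. For every $Q$ with $\rH^1_{\cS_Q^\perp}=0$ and every determinant $\psi$, the following hold.
\begin{itemize}
\item[(1)] The map $R_{\cS_Q}\rightarrow\T_Q$ is an isomorphism.
\item[(2)] $\T_Q[[X]]\cong R^\psi_\Sigma[[Y_1,\dots,Y_g]]\cten\cO[[\Gamma_S]]$, where $g=\frac{(n-1)(n+2)}{2}N-(n^2-1)d_\Sigma$.
\item[(3)] For $v\in\Sigma$, let $r_v$ be any $\Zpb$-valued lift of $\rhob|_{G_v}$ with determinant $\psi|_{G_v}$. There is a point $\rho$ of $\T_Q$ with determinant $\psi$ such that $\rho|_{G_v}$ is conjugate to $r_v$ for all $v\in\Sigma$.
\end{itemize}
\end{thm}
\begin{proof}
By Lemma \ref{unres}, we have
$$\sum_{u\in S\setminus\Sigma}e(\cD_u)-\frac{n(n-1)}{2}N=(n^2-1)(N-d_\Sigma)-\frac{n(n-1)}{2}N=g.$$
So (\ref{ineq}) means that $e(\cS)\geqq0$, and Proposition \ref{aux} provides $Q$.

We prove (1), for which we may enlarge $E$. We first construct one automorphic point of $R_{\cS_Q}$. Choose local lifts $r_u$ as follows. For $u\mid p$, take a crystalline, regular and potentially diagonalizable lift, which exists by Theorem 6.4.4 of \cite{EG23}. For $u\in S\setminus S_p$, take any lift, which exists by Lemma \ref{unres}. For $u\in Q$, take a point which lies on the component of (3) of Lemma \ref{ram} and on no other component. Then (1) of Theorem \ref{known}, applied to $S\cup Q$, gives an automorphic point $\rho_0$ of $R_{\cS_Q}$, with $\pi$ unramified above $p$. The character $\psi_0:=\det\rho_0|_{G_F}$ is unramified at $Q$, so it is a determinant.

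We next describe the components of $\Spec R_{\cS_Q}[1/p]$. By Proposition \ref{smooth} and Theorem \ref{bip}, $R^{\psi_0}_{\cS_Q}$ is an $\cO$-flat domain. Write $\Gamma_S=\Delta\times\Z_p^k$ with $\Delta$ finite, and assume that $E$ contains the values of the characters of $\Delta$. By (\ref{twist}), $R_{\cS_Q}$ is $\cO$-flat and
$$R_{\cS_Q}[1/p]\cong\prod_{\chi:\Delta\rightarrow E^\times}R^{\psi_0}_{\cS_Q}[[Z_1,\dots,Z_k]][1/p].$$
This is a product of domains, and twisting by the characters of $\Delta$ permutes the factors transitively.

By (3) of Theorem \ref{known}, $\rho_0$ lies on an irreducible component $\mathcal{Z}$ of $\Spec R_{S\cup Q}[1/p]$ in which the automorphic points are dense. For $u\in Q$, the image of $\mathcal{Z}$ in $\Spec R^\square_u[1/p]$ under restriction of a universal lift is irreducible and contains $\rho_0|_{G_u}$. By (5) of Theorem \ref{known}, this image is contained in the Ramakrishna component. Hence $\mathcal{Z}\subseteq\Spec R_{\cS_Q}[1/p]$, and $\mathcal{Z}$ is one of the components found above.

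A twist of an automorphic point by a character of finite order of $\Gamma_S$ is automorphic. So the automorphic points are dense in every component of $\Spec R_{\cS_Q}[1/p]$. As $R_{\cS_Q}$ is reduced and $\cO$-flat, this proves (1).

Assertion (2) follows from (1), (\ref{twist}) and Proposition \ref{smooth}. For (3), the $r_v$ define a point of $R^\psi_\Sigma$, which extends to a point of $R^\psi_{\cS_Q}[[X]]$ by sending every $Y_i$ to $0$. By (1), $R^\psi_{\cS_Q}$ is a quotient of $\T_Q$.
\end{proof}

\subsection{Optimality of the bound.}
\begin{thm}\label{negative}
Let $\Sigma\subseteq S_p$ be a set of split places with $d_\Sigma/N>(n+2)/(2n+2)$, and let $\psi$ be a determinant. There are lifts $r_v$ of $\rhob|_{G_v}$ $(v\in\Sigma)$ with determinant $\psi|_{G_v}$ such that no pro-automorphic lift $\rho$ of $\rhob$ with determinant $\psi$ satisfies $\rho|_{G_v}\cong r_v$ over $\Qpb$ for all $v\in\Sigma$.
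\end{thm}
\begin{proof}
Put $D:=(n-1)(n+2)N/2$. The hypothesis says that $D<(n^2-1)d_\Sigma$.

For a finite set $S'\supseteq S$, let $B_{S'}$ be the image of $R^\psi_{S'}$ in $\T_{S'}$ under the map given by (\ref{twist}). Every pro-automorphic lift with determinant $\psi$ is a point of some $B_{S'}$. The twists with determinant $\psi$ of the automorphic points are dense in $\Spec B_{S'}[1/p]$. At such a point $\rho$, the tangent space of $R^\psi_{S'}[1/p]$ is $\rH^1(G_{S'},\mathrm{ad}^0\rho)$, where $\mathrm{ad}^0\rho$ is the trace zero part of $\mathrm{ad}\,\rho$. By (4) of Theorem \ref{known} and the global Euler characteristic formula, its dimension is $(n^2-1)N-n(n-1)N/2=D$. Hence the rigid analytic space $\mathfrak{B}_{S'}$ attached to $B_{S'}$ has dimension at most $D$.

Choose finitely many topological generators $\gamma_{v,i}$ of each $G_v$. The entries of the matrices $r_v(\gamma_{v,i})$ embed the rigid analytic space $\mathfrak{Z}$ attached to $R^\psi_\Sigma$ in an affine space $\mathbb{A}^m$. By Theorem \ref{bip}, $\mathfrak{Z}$ is reduced and of pure dimension $(n^2-1)(\#\Sigma+d_\Sigma)$. Using a universal lift, define
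$$f_{S'}:\mathfrak{B}_{S'}\times(\PGL_n^{\mathrm{an}})^\Sigma\rightarrow\mathbb{A}^m,\qquad(\rho,(g_v))\mapsto(g_v^{-1}\rho(\gamma_{v,i})g_v)_{v,i}.$$
The source is a countable union of affinoids of dimension at most $D+(n^2-1)\#\Sigma<\dim\mathfrak{Z}$, and there are countably many $S'$. By Lemma \ref{baire} in the appendix, some point of $\mathfrak{Z}(\Qpb)$ is in the image of no $f_{S'}$. This point is the required family $(r_v)$.
\end{proof}

\begin{corollary}\label{sharp}
Assume $(\mathrm{H1})$, $(\mathrm{H2})$, $(\mathrm{H3})$ and $\mathrm{End}_{G_v}(\rhob)=\F$ for $v\in\Sigma$. For a determinant $\psi$, the following are equivalent.
\begin{itemize}
\item[(1)] Every family of lifts of the $\rhob|_{G_v}$ $(v\in\Sigma)$ with determinant $\psi$ is isomorphic to the family of local components of a pro-automorphic lift of $\rhob$ with determinant $\psi$.
\item[(2)] $d_\Sigma/N\leqq(n+2)/(2n+2)$.
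\end{itemize}
\end{corollary}
\begin{proof}
We have $h^0(G_v,M)=0$ for $v\in\Sigma$, so (2) is the inequality (\ref{ineq}). Apply Theorem \ref{main} and Theorem \ref{negative}.
\end{proof}

\section{Globalization of arbitrary local representations.}
In this last section the starting point is local. Fix a finite extension $K$ of $\Q_p$ of degree $d$ and an arbitrary representation $\bar r:G_K\rightarrow\GL_n(\F)$, with universal lifting ring $R^\square_{\bar r}$. Put $s:=nd+n+1$.

\subsection{The residual representation.}
We use the following potential automorphy theorem of Emerton and Gee.

\begin{thm}\label{potaut}
Let $m$ be sufficiently large in terms of $n$ and $p$. Let $L$ be an imaginary CM field such that $[L(\zeta_p):L]=p-1$ and all places of $L^+$ above $p$ split in $L$. Let $\rhob:G_{L^+}\rightarrow\cG_n(\F_{p^m})$ be polarized and unramified outside $p$, with $\rhob(G_{L(\zeta_p)})=\GL_n(\F_{p^m})$. There is a finite totally real extension $F^+/L^+$, linearly disjoint from the field cut out by $\rhob$ and $\bar\varepsilon$, in which all places above $p$ split completely, such that $\rhob|_{G_{F^+}}$ is potentially diagonalizably automorphic.
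\end{thm}
\begin{proof}
This is the passage from Proposition A.2 to Corollary A.7 in Appendix A of \cite{EG14}. The local lifts whose existence is assumed there (Conjecture A.3) are provided by Theorem 6.4.4 of \cite{EG23}. The argument is written in \cite{EG14} for a $\rhob$ whose restrictions at the places above $p$ are all isomorphic. It does not use this, since it needs at each such place only a regular potentially diagonalizable lift.
\end{proof}

\begin{prop}\label{residual}
After enlarging $\F$, there are an imaginary CM field $F$, a polarized $\rhob$ unramified outside $p$, and a partition $S_p=\Sigma\sqcup T$ with $\Sigma\neq\emptyset$ and $\#T=s\,\#\Sigma$, such that:
\begin{itemize}
\item[(1)] for $v\in\Sigma$, we have $F_{\tilde v}\cong K$ and $\rhob|_{G_v}\cong\bar r$;
\item[(2)] for $w\in T$, we have $F_{\tilde w}=\Q_p$ and $\rhob|_{G_w}$ is a sum of $n$ distinct unramified characters;
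\item[(3)] $(\mathrm{H1})$, $(\mathrm{H2})$ and $(\mathrm{H3})$ hold with $S=S_p$.
\end{itemize}
\end{prop}
\begin{proof}
We follow the proof of Proposition A.2 of \cite{EG14}, with two kinds of local data. By weak approximation and Krasner's lemma, there is a totally real field $F_0$ with $F_0\otimes_\Q\Q_p\cong K\times\Q_p^s$. Enlarge $\F$ to $\F_{p^m}$ with $m$ large. At the place with completion $K$, prescribe the homomorphism $(\bar r,\bar\varepsilon^{1-n})$ to $\cG_n(\F)$. At the other $p$-adic places, prescribe $(\bar r',\bar\varepsilon^{1-n})$, with $\bar r'$ a sum of $n$ distinct unramified characters. At the real places, send complex conjugation to $j$.

By Proposition 3.2 of \cite{Ca12}, there are a finite extension $L_1^+/F_0$, in which all these places split completely, and a surjection $\rhob:G_{L_1^+}\rightarrow\cG_n(\F)$ with the prescribed restrictions up to conjugacy, which cuts out a field linearly disjoint from $F_0(\zeta_p)$ over $F_0$. The component group of $\cG_n$ defines an imaginary CM quadratic extension $L_1/L_1^+$, split above $p$, with character $\delta$.

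The character $(\nu\circ\rhob)\bar\varepsilon^{n-1}\delta^n$ is trivial at the real and the $p$-adic places. Over the totally real field which it cuts out, $\rhob$ becomes polarized, and the image over the compositum with $L_1(\zeta_p)$ is $\GL_n(\F)$. By Lemma 4.1.2 of \cite{CHT08}, a further solvable totally real extension, split above $p$ and linearly disjoint from the field cut out by $\rhob$ and $\bar\varepsilon$, makes $\rhob$ unramified outside $p$. In particular the quadratic extension becomes unramified at all finite places. The resulting CM field $L$ has a completion equal to $\Q_p$, so $[L(\zeta_p):L]=p-1$.

Now apply Theorem \ref{potaut} and put $F:=LF^+$. The $p$-adic places have split completely at every step, so (1) and (2) hold for a suitable choice of the places $\tilde v$. We have also obtained (H1) and (H2), and (H3) was checked in the proof of Lemma \ref{ord}.
\end{proof}

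We fix these data. Let $\cS$ be the datum of \S3.2, and let $\cS^{\mathrm{ord}}$ be the datum with the ordinary condition at the places of $T$. We have $N=d_\Sigma+\#T$ and $h^0(G_v,M)\leqq n^2-1$. So Lemma \ref{ord} gives
\begin{align*}
e(\cS^{\mathrm{ord}})&=(n-1)\#T-\frac{n(n-1)}{2}d_\Sigma-\sum_{v\in\Sigma}h^0(G_v,M)\\
&\geqq(n-1)\Bigl(s-\frac{nd}{2}-n-1\Bigr)\#\Sigma\geqq0.
\end{align*}
By Proposition \ref{aux}, we can fix $Q$ such that the dual Selmer group of $\cS^{\mathrm{ord}}_Q$ vanishes. It contains $\rH^1_{\cS_Q^\perp}$, so Theorem \ref{main} applies to this $Q$. We also fix one place $v\in\Sigma$, and identify $R^\square_v$ with $R^\square_{\bar r}$.

\subsection{The main theorem.}
It remains to free the determinant at $v$. Let $\Gamma_v$ be the maximal abelian pro-$p$ quotient of $G_v$.

\begin{lemma}\label{cft}
The map $\Gamma_v\rightarrow\Gamma_{S_p}$ is injective.
\end{lemma}
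\begin{proof}
Let $U$ be the part of $\cO_F[1/p]^\times\otimes_\Z\Z_p$ on which $c$ acts by $-1$. Taking the minus part of the exact sequence of class field theory, we get an exact sequence
$$U\rightarrow\prod_{u\in S_p}\widehat{F_{\tilde u}^\times}\rightarrow\Gamma_{S_p},$$
where the hat denotes pro-$p$ completion, so that $\widehat{F_{\tilde v}^\times}=\Gamma_v$. Let $a\in U$ have trivial image at all $u\neq v$. We must show that $a=1$.

The minus part of $\cO_F^\times\otimes_\Z\Z_p$ is the group of $p$-power roots of unity of $F$, which is trivial. Hence the valuations at the places $\tilde u$ embed $U$ in $\Z_p^{S_p}$. Let $\gamma$ generate the $h$-th power of the prime ideal $\tilde v$, for some $h\geqq1$, and put $a_0:=\gamma/\gamma^c\in U$. If $t\in\Z_p$ is the valuation of $a$ at $\tilde v$, then $a^h=a_0^t$. At a place $w\in T$, the element $a_0$ is a unit and is not a root of unity, so it generates a copy of $\Z_p$ in $\widehat{F_{\tilde w}^\times}$. As $a$ is trivial there, $t=0$. Thus $a=1$.
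\end{proof}

\begin{thm}\label{global}
With the data fixed above, the following hold.
\begin{itemize}
\item[(1)] The map $R^\square_{\bar r}\rightarrow\T_Q[[X]]$ given by $g_v^{-1}\rho|_{G_v}g_v$ is faithfully flat.
\item[(2)] Every lift $r:G_K\rightarrow\GL_n(\Zpb)$ of $\bar r$ is conjugate to $\rho|_{G_v}$ for some point $\rho$ of $\T_Q$.
\end{itemize}
In particular, every representation $G_K\rightarrow\GL_n(\Qpb)$ is a local component of a pro-automorphic representation.
\end{thm}
\begin{proof}
Fix a determinant $\psi$. One exists by the proof of Theorem \ref{main}. As in (\ref{twist}), we have $R^\square_{\bar r}\cong R^{\square,\psi}_v\cten\cO[[\Gamma_v]]$. Under the isomorphism in (2) of Theorem \ref{main}, the map in (1) is the completed tensor product of
$$R^{\square,\psi}_v\rightarrow R^\psi_\Sigma[[Y_1,\dots,Y_g]]\qquad\text{and}\qquad\cO[[\Gamma_v]]\rightarrow\cO[[\Gamma_{S_p}]].$$
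The first map is flat by Theorem \ref{bip}, and the second by Lemma \ref{cft}. By the local criterion of flatness, their completed tensor product is flat. It is a local map, so it is faithfully flat.

A lift $r$ is a map $R^\square_{\bar r}\rightarrow\cO'$, where $\cO'$ is the ring of integers of a finite extension of $E$. By (1), the base change of $\T_Q[[X]]$ along this map is a non-zero, $\cO'$-flat, complete noetherian local ring with finite residue field. It therefore has a $\Zpb$-valued point, which proves (2). Finally, every representation of $G_K$ over $\Qpb$ is conjugate to a lift of some $\bar r$.
\end{proof}

\subsection{Density of classical points of fixed level.}
By Theorem 3.3.8 of \cite{Ki08}, the crystalline lifts of $\bar r$ with given regular Hodge--Tate weights form a regular closed subscheme of $\Spec R^\square_{\bar r}[1/p]$, of pure dimension $n^2+dn(n-1)/2$. Its irreducible components are thus disjoint. We enlarge $E$ so that they are geometrically irreducible. If one point of a component is potentially diagonalizable, then all its points are (\S1.4 of \cite{BGGT14}).

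\begin{thm}\label{classical}
Let $C$ be a potentially diagonalizable component, of any regular weight. Consider the points of $C$ which are isomorphic to an unramified twist of $r_\iota(\pi)|_{G_v}$ for some $\pi$ unramified at all finite places not above $Q$. These points are Zariski dense in $C$.
\end{thm}
\begin{proof}
We first prepare the places $w\in T$. Call $a=(a_1,\dots,a_n)\in((p-1)\Z)^n$ \emph{dominant} if $a_i-a_{i+1}\geqq2$ for all $i$. Say that an ordinary lift, with diagonal characters $\chi_1,\dots,\chi_n$, has weight $a$ if $\chi_i\varepsilon^{-a_i}$ is unramified for all $i$. A lift of dominant weight with coefficients in a finite $E$-algebra is semi-stable by \cite{PR94}. It is crystalline, because distinct Frobenius slopes differ by at least $2$. Over $\Zpb$ it is potentially diagonalizable, by Lemma 1.4.3 of \cite{BGGT14}.

Fix a dominant $a^0$. The strictly upper triangular matrices have no $\rH^2$, as in Lemma \ref{ord}. So the ordinary lifts of weight $a^0$ are represented by a power series ring over $\cO$ in $n^2+n(n-1)/2$ variables. They therefore form one component of the space of crystalline lifts of their weight.

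Apply (1) of Theorem \ref{known} as in the proof of Theorem \ref{main}, now with a point of $C$ at each place of $\Sigma$ and an ordinary lift of weight $a^0$ at each place of $T$. We obtain an automorphic point $\rho_0$ of $R_{\cS^{\mathrm{ord}}_Q}$ which lies on $C$ at all places of $\Sigma$ and has weight $a^0$ at all places of $T$. We may assume that $\rho_0$ is $\cO$-valued. Put $\psi:=\det\rho_0|_{G_F}$.

Let $R^C$ be the $\cO$-flat domain, quotient of $R^\square_{\bar r}$, which corresponds to $C$. For $v'\in\Sigma$, let $R^{C,\psi}_{v'}$ be its quotient with determinant $\psi|_{G_{v'}}$. The determinant of every point of $C$ is an unramified twist of $\psi|_{G_{v'}}$, and $C$ is stable under twisting by unramified characters with trivial reduction. Hence $R^C\cong R^{C,\psi}_{v'}[[Z]]$.

Let $R'$ be the quotient of $R^\psi_{\cS^{\mathrm{ord}}_Q}$ on which the restriction to each place of $\Sigma$ factors through $R^C$. This condition is stable under conjugation. By Proposition \ref{smooth},
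\begin{equation}\label{hida}
R'[[X]]\cong(\cten_{v'\in\Sigma}R^{C,\psi}_{v'})[[Y_1,\dots,Y_{g'}]],\qquad g'=(n-1)\#T-\frac{n(n-1)}{2}d_\Sigma.
\end{equation}
So $R'$ is an $\cO$-flat domain, again by Lemma 3.3 of \cite{BGHT11}, and its rigid analytic space $\mathfrak{Y}$ is smooth of dimension $(n-1)\#T$.

We claim that the automorphic points with $\pi$ unramified outside $Q$ are Zariski dense in $\Spec R'$. For $w\in T$, choose an element $\gamma_w$ of the inertia group with $\varepsilon(\gamma_w)=1+p$. The restriction to inertia of a diagonal character $\chi_{w,i}$ is determined by $\chi_{w,i}(\gamma_w)$, and $\chi_{w,n}$ is determined by $\psi$ and the other characters. Consider
$$\kappa:\mathfrak{Y}\rightarrow\mathbb{A}^{(n-1)\#T},\qquad\rho\mapsto(\chi_{w,i}(\gamma_w))_{w\in T,\,1\leqq i\leqq n-1}.$$
A tangent vector at $\rho_0$ killed by $d\kappa$ is a first order deformation which is crystalline at $\Sigma$ and of weight $a^0$ at $T$. It lies in $\rH^1_g(G_{S_p\cup Q},\mathrm{ad}\,\rho_0)$, which is zero by (4) of Theorem \ref{known}. So $\kappa$ maps a neighbourhood of $\rho_0$ isomorphically onto a polydisc.

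The dominant weights with the same sum as $a^0$ are $p$-adically dense among the elements of $\Z_p^n$ with this sum. So the points of this neighbourhood which have dominant weight at every $w\in T$ are Zariski dense in it. They are dense in $\Spec R'$, because $R'$ is a domain. They are crystalline, regular and potentially diagonalizable at all places above $p$. By (2) of Theorem \ref{known} they are automorphic, and by local-global compatibility the corresponding $\pi$ are unramified outside $Q$. This proves the claim.

Finally, let $f\in R^C=R^{C,\psi}_v[[Z]]$ vanish at all the points in the statement. By (\ref{hida}), $R^C$ embeds in $R'[[X,Z]]$. Specialize the image of $f$ at one of the automorphic points of the claim. The resulting power series in $X,Z$ vanishes identically, because these variables only conjugate the restriction to $G_v$ and twist it by an unramified character. By the claim, all coefficients of the image of $f$ are zero. Hence $f=0$.
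\end{proof}

\begin{rem}\label{limits}
We record what is not proved here.
\begin{itemize}
\item[(1)] The case $p\mid2n$ is not covered. If $p$ is odd and divides $n$, Theorem \ref{global} applies to $r\oplus1$, and realizes $r$ as a direct summand of a local component.
\item[(2)] In Theorem \ref{global} the field $F$ depends on $\bar r$. Over a given field, Theorem \ref{main} needs a suitable $\rhob$ as input.
\item[(3)] Our theorems produce points of big Hecke algebras. We do not prove that the corresponding eigenspaces in completed cohomology are non-zero. This would follow from the expected flatness of completed homology over the Hecke algebra; see \cite{So26} for a discussion of the analogous question for patched modules.
\end{itemize}
\end{rem}

\section{Appendix: countable unions of analytic images.}
The following lemma was used in the proof of Theorem \ref{negative}.

\begin{lemma}\label{baire}
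Let $\mathfrak{Z}$ be a non-empty reduced locally closed rigid analytic subspace of $\mathbb{A}^m$ over $E$, of pure dimension $e$. Let $f_j:\mathfrak{Y}_j\rightarrow\mathbb{A}^m$ be countably many morphisms from affinoids of dimension less than $e$. Then $\mathfrak{Z}(\Qpb)$ is not contained in the union of the sets $f_j(\mathfrak{Y}_j(\Qpb))$.
\end{lemma}
\begin{proof}
After enlarging $E$, choose a smooth $E$-point of $\mathfrak{Z}$ and a linear map $\mathrm{pr}:\mathbb{A}^m\rightarrow\mathbb{A}^e$ whose restriction to $\mathfrak{Z}$ is \'etale at this point. Then $\mathrm{pr}(\mathfrak{Z}(E))$ contains a non-empty open subset of $E^e$. The field $E$ has countably many finite extensions $E'$ in $\Qpb$. By Baire's theorem, it suffices to show that $E^e\cap\mathrm{pr}(f_j(\mathfrak{Y}_j(E')))$ is meagre in $E^e$ for all $j$ and $E'$.

By induction on the dimension, $\mathfrak{Y}_j$ is a finite union of smooth, Zariski locally closed subspaces on each of which the differential of $\mathrm{pr}\circ f_j$ has constant rank. This rank is less than $e$. The $E'$-points of such a subspace form a second countable $E'$-analytic manifold. By the constant rank theorem (Part II, Chapter III of \cite{Se92}), the image of this manifold is covered by countably many sets, each of which is the zero locus of a non-zero convergent power series on a ball in $E'^e$. Such a series cannot vanish on a non-empty open subset of $E^e$, for otherwise all its derivatives would vanish at a point. So its zero locus meets $E^e$ in a closed set with empty interior.
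\end{proof}

\end{document}
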